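\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Tc}{\overline{\mathbb T}}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\LL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\ch}{\mathbf c}
\newcommand{\one}{\mathbf 1}
\newcommand{\step}[1]{\smallskip\noindent{\it Step #1.}}
\allowdisplaybreaks

\title[Large deviations of a tagged particle in $d\ge2$]{Large deviations of a tagged particle in asymmetric simple exclusion in dimensions two and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

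\begin{document}

\begin{abstract}
Consider a finite range exclusion process on $\Z^d$, $d\ge2$, with drift $m\neq0$, in which all nearest-neighbor jumps are allowed. Start it from the Bernoulli measure of density $\rho$ with a tagged particle at the origin. We prove that the position $X_t$ of this particle satisfies a full large deviation principle, in the local form $P(X_t=x)=\exp\{-tI(x/t)+o(t)\}$. The rate function $I$ is finite and convex, and it vanishes only at $(1-\rho)m$.

The main tool is a decoupling inequality for exponentially rare events that are separated in the frame moving with the characteristic velocity $(1-2\rho)m$. It requires neither monotonicity of the events nor a change of density.
\end{abstract}

\maketitle

\section{Introduction}

In the simple exclusion process on $\Z^d$, each particle attempts jumps at rate one with displacement law $p$, and an attempt succeeds only if the target is vacant. Formally, this is the Markov process $\eta_t$ on $\{0,1\}^{\Z^d}$ with generator
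\[
\LL f(\eta)=\sum_{x,y}p(y-x)\,\eta(x)(1-\eta(y))\big(f(\eta^{x,y})-f(\eta)\big),
\]
where $\eta^{x,y}$ is $\eta$ with the values at $x$ and $y$ exchanged. The Bernoulli product measures $\nu_\rho$ are invariant; see \cite{KL}, \cite{Li}. Write $m=\sum_z zp(z)$ for the drift. Throughout, $\rho\in(0,1)$ is fixed, $p$ is a probability supported on $\{0<|z|\le R_0\}$ for an integer $R_0$, and
\begin{equation}\label{H}
d\ge2,\qquad p(\pm e_i)>0\ \text{ for }1\le i\le d,\qquad m\ne0\ \text{ if }d=2 .
\end{equation}

Let $P_\rho$, $E_\rho$ refer to the process started from $\nu_\rho(\cdot\,|\,\eta(0)=1)$, and let $X_t$ be the position of the particle that starts at the origin. Then $X_t/t\to(1-\rho)m$ almost surely \cite{Sa}. We show that the probability of every other velocity decays at a well defined, strictly positive exponential rate.

\medskip
\noindent{\bf Plan of the article.}
The rest of this section describes earlier work and our method. The results are in Section \ref{s:results}. Section \ref{s:prelim} collects the tools, including three propositions whose proofs are deferred. The decoupling inequality is proved in Section \ref{s:dec}, and the tagged particle theorems in Section \ref{s:ldp}. Sections \ref{s:second}, \ref{s:density} and \ref{s:regular} contain the deferred proofs.

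\subsection{Earlier work}
Gaussian fluctuations of $X_t$ were obtained in \cite{KV} for symmetric $p$ and in \cite{V95} for $m=0$, outside the one-dimensional nearest-neighbor case, and in \cite{SVY} for $m\neq0$ and $d\ge3$. Variance bounds for $d\le2$ are in \cite{Se}.

The large deviations of a single tagged particle have mostly been studied in the nearest-neighbor model on $\Z$, where particles keep their order and $X_t$ can be read off from the current. The symmetric case is treated in \cite{SV13}, and the totally asymmetric case in \cite{Sep}. For the partially asymmetric model, Sethuraman and Varadhan \cite{SV23} computed the upper tail rate and found the strategies that achieve it. Their article is our starting point. It also notes that negative association of the increments gives existence of the pressure, and so an upper bound at all velocities, but that a matching lower bound does not follow from this.

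Once particles can pass each other, neither the relation with the current nor the association argument is available. For symmetric $p$ and $d\ge3$, the empirical measure of all the trajectories satisfies a large deviation principle in the diffusive scale \cite{QRV}, which is a different question. We know of no earlier large deviation principle for a tagged particle in an asymmetric exclusion process in $d\ge2$.

\subsection{The bulk and the characteristic frame}
In one dimension, a cost of order $t$ is enough to change the macroscopic profile. This can be done initially, or through the nonentropic solutions of \cite{Je}, \cite{V04}, \cite{QT}, and the strategies in \cite{SV23} are of this kind. In $d\ge2$ such changes are too expensive. One then expects that two strategies can be run one after the other, their costs adding.

The obstacle is memory. Conditioning on an atypical displacement biases the whole configuration, and mass conservation makes the bias persist. Covariance bounds do not help, since their errors far exceed the probabilities involved.

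Small disturbances of $\nu_\rho$ travel with the characteristic velocity
\[
\ch=(1-2\rho)m .
\]
In the frame moving with this velocity, the environment should therefore resemble a static one, with distant regions nearly independent. If so, two trajectories can be decoupled by placing them in different regions, as for walks in a static random environment \cite{V03}. We prove the required independence, as a lower bound, at the large deviation scale.

\subsection{Discussion of main results}
Theorems \ref{t:ldp} and \ref{t:zero} give the large deviation principle and identify the zero of the rate function. They rest on the decoupling inequality, Theorem \ref{t:dec}. Decoupling inequalities for conservative systems have been developed for multiscale arguments, for instance in \cite{BT}, \cite{HKT}, \cite{ABHS}, \cite{PV}. Those are covariance bounds, or concern monotone events and use a change of density, and they have additive errors. Ours has a multiplicative error and applies to events that need not be monotone.

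To prove it, we take noise conditioned on the first event in one region, and noise conditioned on the second event elsewhere. We show that, near each region, the glued process differs from the conditioned one at very few sites. We remove these differences by creating and destroying a few particles. We then undo these illegal moves one at a time, steering each resulting second class particle away from both regions.

Two estimates are needed. The first is an exponential tail bound for the second class particle. We obtain it by Davies' method \cite{Da} (used for symmetric exclusion in \cite{La}), in the Fourier--Walsh representation of \cite{SVY}, \cite{LQSY}. The second says that a cost of order $t$ cannot sustain a sizable region of the wrong density. For $d\ge3$ this follows from Yau's logarithmic Sobolev inequality \cite{Yau}. For $d=2$ the Dirichlet form alone is not enough. There we exploit the nonlinearity of the flux, through a microscopic version of Varadhan's interaction identity, in the spirit of \cite{GP}.

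We do not obtain a closed formula for $I$. The cases excluded by \eqref{H}, among them totally asymmetric kernels and $d=1$ with overtaking, are not treated.

\section{Results}\label{s:results}

\subsection{Large deviation principle}

\begin{thm}\label{t:ldp}
Assume \eqref{H}. There is a convex function $I:\R^d\to[0,\infty)$, with $I(v)/|v|\to\infty$ as $|v|\to\infty$, such that for every $K<\infty$
\begin{equation}\label{local}
\lim_{t\to\infty}\ \max_{x\in\Z^d,\ |x|\le Kt}\Big|\frac1t\log P_\rho(X_t=x)+I(x/t)\Big|=0 .
\end{equation}
Consequently, for every Borel set $B\subset\R^d$,
\[
-\inf_{B^\circ}I\le\liminf_{t\to\infty}\frac1t\log P_\rho\Big(\frac{X_t}t\in B\Big)
\le\limsup_{t\to\infty}\frac1t\log P_\rho\Big(\frac{X_t}t\in B\Big)\le-\inf_{\overline B}I ,
\]
and $t^{-1}\log E_\rho[e^{\lambda\cdot X_t}]\to\sup_v\{\lambda\cdot v-I(v)\}$ for every $\lambda\in\R^d$.
\end{thm}

\begin{thm}\label{t:zero}
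Assume \eqref{H}. Then $I(v)=0$ if and only if $v=(1-\rho)m$.
\end{thm}

\subsection{Decoupling of rare events}
Let $N$ be a large time horizon and $M=\lfloor N^2\rfloor$. We work on the torus $\T=(\Z/M\Z)^d$, viewed inside $\Tc=(\R/M\Z)^d$. Each ordered pair $(x,y)$ of sites carries a Poisson clock of rate $p(y-x)$. A \emph{ring} of this clock moves a particle from $x$ to $y$ if $x$ is occupied and $y$ is vacant, and we then say that a \emph{jump} is made from $x$. Let $\PP$ be the law of the clocks and of an independent initial configuration $\eta_0\sim\nu_\rho$.

For $\alpha>0$, put
\[
T=N^\alpha,\qquad w=NT^{-1/6}.
\]
A \emph{grid} is a sequence $0=t_0<\dots<t_n=N$ with $T/2\le t_{k+1}-t_k\le T$, and \emph{step $k$} is the interval $(t_k,t_{k+1}]$. The \emph{record} in a set $U\subset\Tc$ consists of the following data, for each step $k$:
\begin{itemize}
\item the values $\eta_{t_k}(x)$ at the sites with $x-\ch t_k\in U$;
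\item the ordered list, without times, of the jumps made from these sites in step $k$.
\end{itemize}

\begin{thm}\label{t:dec}
Assume \eqref{H}. There is $\alpha=\alpha(d)\in(0,1/2)$ such that the following holds for all large $N$ and every grid. Let $U^1,U^2\subset\Tc$ be at distance at least $22w$. For $i=1,2$, let $A^i$ be an event determined by the record in $U^i$, with $\PP(A^i)\ge e^{-N\log N}$. Then
\[
\PP(A^1\cap A^2)\ \ge\ e^{-N^{19/20}}\,\PP(A^1)\,\PP(A^2).
\]
\end{thm}

\section{Preliminaries}\label{s:prelim}

Constants $c,C>0$ depend only on $p$ and $\rho$ unless indicated. The exponent $\alpha$ is small, depending only on $d$, and $N$ is large. We set
\[
\kappa=1/20,\qquad \Delta=\lceil N^{2/3}\rceil,\qquad \sigma=\lceil T^{4/5}\rceil .
\]
An event is \emph{negligible} if its probability is at most $\exp(-cN\log^2N)$.

\subsection{Samples and chains}\label{s:chains}
The \emph{word} of step $k$ is the ordered list of its rings. A \emph{sample} $\omega$ consists of $\eta_0$ and the words of all the steps. Given the lengths of the words, the rings are i.i.d., and applying one such random ring preserves $\nu_\rho$.

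A ring applied to two configurations does not increase the number of sites where they disagree. A single disagreement remains single; it is the second class particle.

A \emph{chain} is a chronological sequence of rings in which consecutive rings share a site. In a time interval of length $s$, the expected number of chains of $j$ rings whose $i$th ring touches a given site is at most $(Cs)^j/j!$. In particular, the processes on $\T$ and $\Z^d$ can be coupled so that, with probability at least $1-e^{-N^2}$, they have the same tagged trajectory and agree within distance $N$ of it up to time $N$. We pass between the two settings without further comment.

Let $R=\lceil C_0T\rceil$ and $R_1=R_0(R+3)+\lceil|\ch|T\rceil$. A ring is \emph{fast} if it belongs to a chain of $R$ rings of one step. A site is \emph{fast} in step $k$ if a fast ring of that step touches the ball of radius $R_1$ around it. We fix $C_0\ge1$ so large that
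\begin{equation}\label{fast}
\PP(y\text{ is fast in step }k)\le e^{-10T}.
\end{equation}
We use the following elementary facts.
\begin{enumerate}
\item[(F1)] In one step, a site is touched by fewer than $R$ rings that are not fast. Whether $y$ is fast is determined by the rings within distance $3R_1$ of $y$. If $y$ is not fast, these rings and the starting configuration in the same ball determine the value at $y$ at the end of the step, and the path during the step of a second class particle started at $y$.
\item[(F2)] Suppose that, in one step, two evolutions use the same rings touching a set $D$. Then any disagreement in $D$ can be traced back along a chain, either to a disagreement at the start of the step or to a site outside $D$.
\end{enumerate}

\subsection{Inserting rings}

\begin{lem}\label{l:insert}
Let $E,E'$ be sets of samples and $1\le j\le N$. Suppose that every sample in $E$ has at most $N^{3d}$ rings, and can be turned into a sample in $E'$ by inserting at most $j$ rings into its words. Then $\PP(E')\ge N^{-Cj}\PP(E)$.
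\end{lem}

\begin{proof}
In a step of length $s$, the word $(x_1,y_1)\cdots(x_l,y_l)$ has probability
$e^{-sM^d}(s^l/l!)\prod_ip(y_i-x_i)$. Each insertion therefore multiplies the probability of a sample by at least $N^{-C}$. A sample in $E'$ arises from at most $N^{Cj}$ samples in $E$.
\end{proof}

\begin{lem}\label{l:move}
(a) The values at $x$ and $y$ can be exchanged, leaving all others unchanged, by at most $C|x-y|$ rings located within distance $C|x-y|$ of $x$.

(b) Suppose that the particle at $x$ is tagged and that there is a hole within distance $h$ of $x$. Then at most $C(|x-y|+h)$ rings bring the tagged particle to any given site $y$. If $y$ was occupied, they can be chosen so as to restore the unlabeled configuration.

(c) For $t\ge1$ and $|x|\le Kt$, we have $P_\rho(X_t=x)\ge e^{-C_Kt}$.
\end{lem}

\begin{proof}
By \eqref{H}, an exchange between neighbors takes at most one ring. Composing such exchanges along a path, forward and then back, gives (a). Since $d\ge2$, the path may be chosen to avoid any given third site.

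For (b), fix a shortest path from $x$ to $y$. Bring the hole to the next site of this path without touching the tagged particle, and let the tagged particle jump. Repeat with the hole it leaves behind. This takes $l\le C(|x-y|+h)$ unit moves. The sites that have gained a particle can therefore be paired with those that have lost one, with total distance at most $l$. If $y$ was occupied, it is not among them, and we exchange the pairs along paths avoiding $y$.

For (c), require a hole at $e_1$ initially. Divide $[0,t]$ into $\lceil C_Kt\rceil$ equal intervals, and perform one exchange of the procedure in (b) in each interval until $x$ is reached. For this it suffices that, among the clocks touching the cube of radius $3$ around the tagged particle, only one prescribed clock rings, once, or that none rings. Given the past, this has probability at least $c_K$ in each interval.
\end{proof}

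\subsection{The second class particle}
Let $Z_t$ be the position of a second class particle on $\Z^d$ that starts at the origin, the other sites having law $\nu_\rho$. The next bound is proved in Section \ref{s:second}.

\begin{prop}\label{p:second}
For $T\ge1$, $0\le t\le T$ and $z\in\Z^d$,
\[
P(Z_t=z)\le C\exp\{-c\,|z-\ch t|\,T^{-3/4}\}.
\]
\end{prop}

\subsection{Regions of atypical density}
Fix a smooth probability density $\iota$ supported in the unit ball. Let $\iota_r$ be the convolution of $r^{-d}\iota(\cdot/r)$ with the indicator of a unit cube, so that $\sum_y\iota_r(x-y)=1$ for all $x$. Define
\[
u_r(x)=\sum_{y\in\T}\iota_r(x-y)(\eta(y)-\rho),\qquad x\in\Tc .
\]
Then $|u_r|\le1$ and $|\nabla u_r|\le C/r$. We prove the following in Section \ref{s:density}.

\begin{prop}\label{p:density}
(a) There are $\gamma=\gamma(d)>0$ and $r_*\in[N^\gamma,N^{\kappa/(2d+4)}]$ such that, outside a negligible event, $\eta_t$ satisfies
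\[
\#\{y\in\T:|u_{r_*}(y)|>N^{-\gamma}\}\le N^\kappa/4
\]
for all $t\in[0,N]$ except a set of measure $N^{1-\gamma}$.

(b) Let $d=2$ and $\epsilon>0$. There are arbitrarily large integers $k$ with the following property. For large $N$, with $P_\rho$-probability at least $1-e^{-cN}$, the density of $\eta_t$ in $X_t+[-k,k]^2$ is within $\epsilon$ of $\rho$ for all $t\in[0,N]$ except a set of measure $\epsilon N$.
\end{prop}

\subsection{Regular samples}
Fix a $1$-Lipschitz function $\varphi:\Tc\to[0,dM]$. We call $\varphi_k(x)=\varphi(x-\ch t_k)$ the \emph{level} of $x$ in step $k$. Note that $|\varphi_{k+1}-\varphi_k|\le R_1$.

Given a sample, a site $y$ that is not fast in step $k$ is \emph{bad} in that step if one of the following holds.
\begin{enumerate}
\item[(B1)] The disagreement created by flipping $\eta_{t_k}(y)$ ends the step at distance more than $\sigma$ from $y+\ch(t_{k+1}-t_k)$.
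\item[(B2)] For some integer $1\le a\le\varphi_{k+1}(y)-\sigma$, replacing $\eta_{t_k}$ on $\{\varphi_k<a\}$ by fresh Bernoulli$(\rho)$ variables changes $\eta_{t_{k+1}}(y)$ with probability more than $N^{-4d}$.
\end{enumerate}
In (B2) the sample is fixed, and only the fresh variables are random. A sample is \emph{regular} if it has the following three properties.
\begin{enumerate}
\item[(R1)] It has at most $N^{3d}$ rings. The number of fast rings and fast sites, summed over all steps, is at most $N^{1+\kappa}$.
\item[(R2)] At all times, every cube of side $\Delta$ contains a hole and at least $N^{5/4}$ particles.
\item[(R3)] At most $NT^{-2}$ steps have more than $N^\kappa$ bad sites.
\end{enumerate}

\begin{prop}\label{p:regular}
The event that the sample is not regular is negligible, uniformly in $\varphi$ and the grid.
\end{prop}

This is deduced from Propositions \ref{p:second} and \ref{p:density} in Section \ref{s:regular}.

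\section{Proof of Theorem \ref{t:dec}: decoupling}\label{s:dec}

\step{1: Levels and barriers}
We may assume that $U^1,U^2$ are nonempty. Let $F$ be the set of points at distance at least $10w$ from $U^1\cup U^2$, which is nonempty, and take $\varphi=\operatorname{dist}(\cdot,F)$. Then $\varphi\ge10w$ on $U^1\cup U^2$. The set $\{\varphi>0\}$ is the union of the $10w$-neighborhoods of $U^1$ and $U^2$, and these are at least $2w$ apart. In step $k$, a site $x$ is on \emph{side $i$} if $x-\ch t_k$ lies in the $i$th neighborhood. A ring \emph{crosses} level $a$ if exactly one of its two sites has level at least $a$.

Suppose that up to three regular samples are given. Call a step \emph{exceptional} if one of them has more than $N^\kappa$ bad sites in it, and \emph{ordinary} otherwise. Let $b_k(a)$ be the total number, over these samples, of the following objects in step $k$: fast sites in the strip $\{|\varphi_k-a|\le4R_1\}$, fast rings touching the strip, and, if the step is ordinary, bad sites in the strip.

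A \emph{barrier} is an integer sequence with $a_{k+1}=a_k+\sigma$ for ordinary $k$, and $a_{k+1}=a_k+3R_1$ for exceptional $k$. By (R3), its total increase is at most $CNT^{-1/5}\le w$. By (R1), $\sum_k\sum_{a\in\Z}b_k(a)\le CTN^{1+\kappa}$. Averaging over the starting value shows that every interval of length $w$ contains the starting value of a barrier with
\begin{equation}\label{barrier}
\sum_kb_k(a_k)\le CT^{7/6}N^\kappa .
\end{equation}

\step{2: Gluing the noise}
Take two independent copies of the initial configuration and the clocks, with samples $\omega^1,\omega^2$. Form a third copy, with sample $\omega^0$, as follows. Let $O$ be the $11w$-neighborhood of $U^1$. Take the initial values in $O$ from the first copy, and the others from the second. In step $k$, take the clock of $(x,y)$ from the first copy if $x-\ch t_k\in O$, and from the second otherwise. Under $\PP\otimes\PP$, the third copy has law $\PP$.

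Now condition each $\omega^i$, $i=1,2$, to be regular and to lie in $A^i$. By Proposition \ref{p:regular},
\begin{equation}\label{dens}
\text{the conditional law of }\omega^0\text{ is at most }\ \frac{4}{\PP(A^1)\PP(A^2)}\,\PP .
\end{equation}
In particular, $\omega^0$ is regular with conditional probability at least $1/2$.

In Steps 3 and 4 we fix such a triple of regular samples, with evolutions $\eta^0,\eta^1,\eta^2$. On side $i$, the samples $\omega^0$ and $\omega^i$ have the same initial values, and the rings touching that side are the same and come in the same order.

\step{3: The glued process makes few errors}
Choose a barrier satisfying \eqref{barrier} with $a_0\in[w,2w]$. Fix $i\in\{1,2\}$. Let $D_k$ be the part of side $i$ where $\varphi_k\ge a_k$, and let $n_k$ be the number of disagreements between $\eta^0_{t_k}$ and $\eta^i_{t_k}$ in $D_k$. We claim that
\begin{equation}\label{few}
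n_k\le N^{2\kappa}\quad\text{for all }k .
\end{equation}

We first note a consequence of (F2).
\begin{enumerate}
\item[$(*)$] Suppose that two evolutions start step $k$ with the same values on the part of side $i$ where $\varphi_k\ge a$, and use the same rings touching it. At the end of the step, their number of disagreements on side $i$ at levels $\varphi_k\ge a+R_1$ is at most the number of fast rings crossing level $a+R_1$.
\end{enumerate}
Indeed, this number can increase only at a crossing ring that touches a disagreement, and then by at most one. By (F2), such a ring ends a chain of at least $R$ rings.

Let $j\in\{0,i\}$, and let $\Phi^j$ be the map that applies the $k$th word of $\omega^j$. Take a fresh $\xi\sim\nu_\rho$. Let $\zeta^j$ equal $\eta^j_{t_k}$ on $D_k$ and $\xi$ elsewhere. Write $\|\cdot\|$ for the $\ell^1$ norm on $D_{k+1}$. Then
\begin{gather*}
E_\xi\|\Phi^j\eta^j_{t_k}-\Phi^j\zeta^j\|\le b_k(a_k)+N^{-2d},\\
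\|\Phi^0\zeta^0-\Phi^0\zeta^i\|\le n_k,\qquad
\|\Phi^0\zeta^i-\Phi^i\zeta^i\|\le b_k(a_k).
\end{gather*}

For the first inequality, $(*)$ handles the sites with $\varphi_k\ge a_k+R_1$. In an exceptional step, all sites of $D_{k+1}$ are of this kind. In an ordinary step, the remaining ones lie in the strip and have $\varphi_{k+1}\ge a_k+\sigma$. By (F1) and (B2), each of them that is neither fast nor bad contributes at most $N^{-4d}$.

The second inequality holds because $\zeta^0$ and $\zeta^i$ disagree at exactly $n_k$ sites. The third is $(*)$ with $a=a_k-2R_1$.

The triangle inequality now gives $n_{k+1}\le n_k+3b_k(a_k)+2N^{-2d}$. As $n_0=0$, \eqref{few} follows from \eqref{barrier}.

\step{4: Correcting the errors by resets}
A \emph{reset} is an instruction, placed somewhere in a word, that sets a given site to a given value. Let $E_j$ be the set of samples to which one can add at most $j$ resets, all at levels at most $6w$, so that the resulting records in $U^1$ and $U^2$ are those of samples in $A^1$ and $A^2$ respectively. Thus $E_0=A^1\cap A^2$. We show that $\omega^0\in E_{j_0}$, where $j_0=\lfloor N^{3\kappa}\rfloor$.

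For an integer $b\in[4w,5w]$, define a spliced trajectory. In step $k$, it equals $\eta^i$ on the part of side $i$ where $\varphi_k\ge b$, for $i=1,2$, and it equals $\eta^0$ elsewhere. It starts from $\eta^0_0$, and its record in $U^i$ is that of $\omega^i$. It follows the rings of $\omega^0$ except in two situations:
\begin{itemize}
\item a ring crosses level $b$ on side $i$ and touches a disagreement between $\eta^0$ and $\eta^i$;
\item at a grid time, the level of such a disagreement passes $b$.
\end{itemize}
Each occurrence is corrected by at most two resets.

By (F2), a ring of the first kind is either fast, or within distance $R_1$ of a disagreement present in $D_k$ at time $t_k$; here we use $a_k\le3w$. By (R1), (F1) and \eqref{few}, there are at most $CN^{1+2\kappa}T^{d+1}$ such rings over all $k$ and $b$. Each crosses boundedly many integer levels. Each disagreement at a grid time gives an occurrence of the second kind for at most $CT$ values of $b$.

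Averaging over $b$, we find a value that needs at most $CN^{1+2\kappa}T^{d+1}/w\le j_0$ resets. Together with \eqref{dens}, this gives
\begin{equation}\label{Ej0}
\PP(E_{j_0})\ge\tfrac18\,\PP(A^1)\PP(A^2).
\end{equation}

\step{5: Removing one reset}
We claim that, for $1\le j\le j_0$,
\begin{equation}\label{remove}
\PP(E_{j-1})\ge N^{-C\Delta N^{2\kappa}}\big(\PP(E_j)-e^{-cN\log^2N}\big).
\end{equation}

First discard the samples that violate (R1). There are then at most $N^{Cj}$ possible patterns of at most $j$ resets. For a fixed pattern, the configuration at any stage has law at most $C^j\nu_\rho$, since a random ring preserves $\nu_\rho$ and a reset multiplies the bound on the density by a constant. Let $k_0$ be the step containing the last reset. From time $t_{k_0+1}$ on, the evolution is an exclusion process with such an initial law.

By Proposition \ref{p:regular}, its proof of (R2), and a union bound over the patterns, we may discard a further negligible set. For each remaining sample and every pattern, the evolution satisfies (R2), and it satisfies (R3) for the steps after $k_0$.

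Take a remaining sample in $E_j\setminus E_{j-1}$, and let $\zeta$ be its evolution with a suitable pattern. Declare step $k_0$ exceptional. As in Step 1, choose a barrier $(a_k)_{k\ge k_0}$ for $\zeta$ that satisfies \eqref{barrier}, with $a_{k_0}\in[7w,8w]$. Then $a_k\le9w$.

Now omit the last reset. From that moment on, the new evolution differs from $\zeta$ at one moving site $z$, whose level is initially at most $6w$. We \emph{push} $z$ back in two situations:
\begin{itemize}
\item at the start of a step $k>k_0$, if $\varphi_k(z)>a_k$;
\item during step $k$, whenever a ring makes $\varphi_k(z)>a_k+R_1$.
\end{itemize}
A push is made as follows. The function $\varphi$ decreases at unit rate toward the nearest point of $F$. So there is a cube of side $\Delta$, within distance $C\Delta$ of $z$, on which $\varphi_k\le a_k$. By (R2), it contains a site $z'$ with $\zeta(z')=\zeta(z)$. We insert at most $C\Delta$ rings that exchange the values of the new evolution at $z$ and $z'$, by Lemma \ref{l:move}(a). This moves the disagreement to $z'$.

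A push during step $k$ is triggered by a ring that ends a chain of at least $R$ original rings. This ring is fast and touches the strip, so there are at most $b_k(a_k)$ such pushes.

If $b_k(a_k)=0$, no push is needed at the start of step $k+1$ either. To see this, let $y$ be the position of $z$ at the beginning of step $k$, after any push, and consider three cases.
\begin{itemize}
\item The step is exceptional. Then $z$ ends it with $\varphi_{k+1}(z)\le a_k+2R_1\le a_{k+1}$.
\item The step is ordinary and $y$ is in the strip. Then $y$ is neither fast nor bad, and (B1) gives $\varphi_{k+1}(z)\le a_k+\sigma=a_{k+1}$.
\item $\varphi_k(y)<a_k-4R_1$. Then $z$ cannot pass level $a_k-R_1$ without using a fast ring that touches the strip, so $\varphi_{k+1}(z)\le a_k$.
\end{itemize}

By \eqref{barrier}, there are at most $N^{2\kappa}$ pushes in all. The disagreement and the inserted rings stay below level $9w+C\Delta<10w-R_0$, so the records are those of $\zeta$. The sample with the inserted rings therefore lies in $E_{j-1}$, and Lemma \ref{l:insert} gives \eqref{remove}.

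\step{6: Conclusion}
Start from \eqref{Ej0} and apply \eqref{remove} $j_0$ times. The successive lower bounds all exceed $e^{-3N\log N}$, so the negligible term costs at most a factor $2$ each time. The total loss is at most $\exp\{CN^{2/3+5\kappa}\log N\}$. Since $2/3+5\kappa=11/12<19/20$, the theorem follows. \qed

\section{Proofs of Theorems \ref{t:ldp} and \ref{t:zero}}\label{s:ldp}

\subsection{Proof of Theorem \ref{t:ldp}}
Write $Q_t(x)=P_\rho(X_t=x)$ and $\beta=\alpha/20$. The main point is the inequality
\begin{equation}\label{super}
Q_{t+s}(x+y)\ge e^{-(t+s)^{1-\beta}}Q_t(x)Q_s(y).
\end{equation}
We prove it for $|x|\le Kt$, $|y|\le Ks$ and $t,s\ge\sqrt N$, where $N=t+s$ is large depending on $K$.

\step{1: Localizing the two trajectories}
Use a grid that contains $t$. Let $A$ be the event that there is a particle at $0$ at time $0$, and that it is at $x$ at time $t$. For $z\in\Z^d$, let $B_z$ be the event that there is a particle at $x+z$ at time $t$, and that it is at $x+z+y$ at time $N$. Up to $e^{-N^2}$, their $\PP$-probabilities are $\rho Q_t(x)$ and $\rho Q_s(y)$. These are at least $e^{-C_KN}$ by Lemma \ref{l:move}(c). The number of jumps of a given particle is dominated by a Poisson$(N)$ variable. At the cost of a factor $2$, we may therefore add to each event that the particle makes at most $N\log^2N$ jumps.

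Cut each trajectory, at grid times or just after jumps, into at most $J=CT^{1/6}\log^2N$ pieces. We do so in such a way that each piece has at most $w$ jumps and meets at most $w/T$ steps. If a piece starts at site $x'$ in step $k$, its \emph{anchor} is $x'-\ch t_k$. In the moving frame, the piece and any jump at which it starts stay in the ball of radius $Cw$ around the anchor.

There are at most $N^{CJ}$ lists of anchors. Losing this factor, we restrict $A$ and $B_0$ to subevents on which the lists are fixed. We restrict $B_z$ to the translate of the subevent of $B_0$. Let $U^1$ be the union of the balls of the first trajectory.

\step{2: Separating them}
Discard each piece of the second trajectory whose ball comes within $22w$ of $U^1$. Let $z$ be uniform in a centered cube of side $N'=NT^{-1/18}$. As $d\ge2$, the expected number of discarded pieces is at most
\[
CJ^2(w/N')^2\le CT^{1/9}\log^4N .
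\]
Fix a $z$ for which this bound holds, and let $U^2$ be the union of the balls of the retained pieces.

Let $A^1$ be the event that the record in $U^1$ is that of some sample in $A$. Define $A^2$ in the same way from $U^2$ and $B_z$. By Theorem \ref{t:dec},
\begin{equation}\label{both}
\PP(A^1\cap A^2)\ge e^{-N^{19/20}}N^{-CJ}Q_t(x)Q_s(y).
\end{equation}
By Proposition \ref{p:regular}, at least half of this probability comes from samples satisfying (R1) and (R2).

\step{3: Passing the tag}
Take such a sample. The particle from the origin reaches $x$ at time $t$, because its jumps can be read from the record in $U^1$. In the same way, each retained piece of a trajectory from $B_z$ is followed by some particle, and these pieces occur in their original order.

We now insert rings so that the tagged particle follows all these stretches and ends at $x+y$. Consider a gap between consecutive stretches, or after the last one, in which $j\ge0$ pieces were discarded. It meets at most $2+jw/T$ steps. Its endpoints are within $Cjw$ of each other, apart from the shift $z$, which enters the first and last gaps.

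By (R1) and (R2), at the start of the gap there is a particle within $C\Delta$ of the tagged one that is never moved by a fast ring. Move the tag to it by Lemma \ref{l:move}(b), restoring the unlabeled configuration. This particle makes fewer than $R$ jumps per step, so it travels at most $C(jw+T)$ during the gap. At the end of the gap, move the tag in the same way to the particle that begins the next stretch. At time $N$, move the tagged particle to $x+y$.

None of these insertions, except the last, alters the unlabeled configuration. The number of inserted rings is at most
\[
C\big(N'+wT^{1/9}\log^4N+J\Delta\big)\le NT^{-1/18}\log^5N .
\]
Lemma \ref{l:insert} and \eqref{both} now give \eqref{super}.

\step{4: The rate function}
Put $S(t,x)=-\log Q_t(x)\ge0$. We use the theorem of de Bruijn and Erd\H os \cite[Theorem 23]{dBE} in the following form. If $s_n\ge0$, and $s_{n+k}\le s_n+s_k+C(n+k)^{1-\beta}$ whenever $n/2\le k\le2n$, then $s_n/n$ has a finite limit. Let $v'$ be a rational vector with denominator $l$. By \eqref{super} and Lemma \ref{l:move}(c), $S(nl,nlv')/(nl)$ converges to a limit $I(v')$.

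Now let $t_n\to\infty$ and $x_n/t_n\to v\in\R^d$. Given $\delta\in(0,1/2)$, take a rational $v'$ with $|v-v'|<\delta$, and multiples $t_n^\pm=(1\pm\delta)t_n+O(1)$ of its denominator. The space-time increments from $(t_n^-,t_n^-v')$ to $(t_n,x_n)$, and from there to $(t_n^+,t_n^+v')$, have speed at most $|v|+3$ for large $n$. So \eqref{super} and Lemma \ref{l:move}(c) yield
\[
(1+\delta)I(v')-C_v\delta\le\liminf_n\frac{S(t_n,x_n)}{t_n}\le\limsup_n\frac{S(t_n,x_n)}{t_n}\le(1-\delta)I(v')+C_v\delta .
\]
Hence $S(t_n,x_n)/t_n$ converges to a finite limit $I(v)$ that does not depend on the sequence. This implies that $I$ is continuous and that \eqref{local} holds. By \eqref{super} with $t=s$, $I$ is midpoint convex, and so convex.

Poisson domination gives $P_\rho(|X_t|\ge Kt)\le e^{-ctK\log K}$ for large $K$. This yields superlinear growth of $I$ and exponential tightness. The large deviation principle follows from \eqref{local}, because a ball of radius $Kt$ has polynomially many sites. The formula for the pressure follows from Varadhan's lemma. \qed

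\subsection{Proof of Theorem \ref{t:zero}}
It suffices to show that $P_\rho(|X_t-(1-\rho)mt|\ge\epsilon t)$ decays exponentially for each $\epsilon>0$. The process $\xi_t=\eta_t(X_t+\cdot)$ is stationary, with law $\nu^0=\nu_\rho(\cdot\,|\,\xi(0)=1)$; see \cite{Li}. Moreover,
\[
X_t-(1-\rho)mt+\int_0^t\sum_zzp(z)(\xi_s(z)-\rho)\,ds
\]
is a martingale with bounded jumps and bounded jump rate. So we need only prove exponential concentration at $0$ of the time average of $\xi_s(z)-\rho$, for each $z\neq0$.

For a density $f$ with respect to $\nu^0$, let $D'(f)$ be the sum of $\nu^0[(\sqrt f(\xi^{x,y})-\sqrt f(\xi))^2]$ over nearest-neighbor bonds that avoid the origin. The Dirichlet form of $\xi_t$, evaluated at $\sqrt f$, is at least $cD'(f)$. The function $h(x)=\nu^0[f\,(\xi(x)-\rho)]$ tends to $0$ at infinity. By the Schwarz inequality, its Dirichlet energy on $\Z^d\setminus\{0\}$ is at most $CD'(f)$.

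This graph is connected, and it is transient if $d\ge3$. Hence $|\nu^0[fg]|\le C_g\sqrt{D'(f)}$ for $g=\xi(z)-\xi(z')$ with $z,z'\ne0$, and, if $d\ge3$, also for $g=\xi(z)-\rho$. The Feynman--Kac bound \eqref{FK} below then gives
\[
E_\rho\exp\Big\{\lambda\int_0^tg(\xi_s)\,ds\Big\}\le e^{C_g\lambda^2t},\qquad\lambda\in\R .
\]
This settles $d\ge3$. For $d=2$, it allows us to replace $\xi(z)$ by the average of $\xi$ over $[-k,k]^2\setminus\{0\}$, and Proposition \ref{p:density}(b) completes the proof. \qed

\section{Proof of Proposition \ref{p:second}: the second class particle}\label{s:second}

\step{1: A weighted norm}
For finite $A\subset\Z^d$, let
\[
\psi_A=\prod_{x\in A}\frac{\eta(x)-\rho}{\sqrt{\rho(1-\rho)}} .
\]
These functions form an orthonormal basis of $L^2(\nu_\rho)$. Let $p_s$ and $p_a$ be the even and odd parts of $p$, and write $A^{xy}=(A\setminus\{x\})\cup\{y\}$. A direct computation (cf.\ \cite{SVY}, \cite{LQSY}) gives $\LL=\mathcal S+\mathcal A_0+\mathcal A_+-\mathcal A_+^*$. Here, with all sums over $x\in A$ and $y\notin A$,
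\begin{gather*}
\mathcal S\psi_A=\sum p_s(y-x)(\psi_{A^{xy}}-\psi_A),\qquad
\mathcal A_0\psi_A=-(1-2\rho)\sum p_a(y-x)\psi_{A^{xy}},\\
\mathcal A_+\psi_A=2\sqrt{\rho(1-\rho)}\sum p_a(y-x)\psi_{A\cup\{y\}} .
\end{gather*}
Let $f(A)$ be the coefficients of $f=e^{t\LL}\psi_{\{0\}}$. Then $f(\emptyset)=0$, and $f(\{-z\})=P(Z_t=z)$ by the basic coupling.

Fix $e\in\{\pm e_i\}$ and $\theta\in(0,1]$. For $A\neq\emptyset$, put $h(A)=\max_{x\in A}e\cdot x$ and $W(A)=e^{\theta h(A)}$. A point attaining the maximum is a \emph{leader}. Let $g(A)\ge0$ be the difference between the two largest values of $e\cdot x$ on $A$, counted with multiplicity, with $g=\infty$ for singletons. Call $A$ \emph{crowded} if $g(A)\le R_0$. Define
\begin{gather*}
\cN=\sum_AW(A)f(A)^2,\qquad \cC=\sum_{A\text{ crowded}}W(A)f(A)^2,\\
\cE=\sum_A\sum_{x\in A,\,y\notin A}p_s(y-x)W(A)\big(f(A^{xy})-f(A)\big)^2 .
\end{gather*}
By the chain bound of Section \ref{s:chains}, $f$ and $\LL f$ are approximated by functions of a box, with an error superexponentially small in its side. So the sums below converge, and $\frac d{dt}\cN=2\langle Wf,\LL f\rangle$.

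\step{2: Two inequalities}
Let $n(A)=\#\{x\in A:e\cdot x\ge h(A)-R_0\}$. For every integer $J\ge1$,
\begin{equation}\label{hardy}
\cC\le C(\cN/J+J\cE),\qquad \sum_An(A)W(A)f(A)^2\le C(\cN+\cE).
\end{equation}

For the first inequality, choose a leader of each crowded $A$, and let $A_j$ be $A$ with this leader moved by $je$. Then
\[
f(A)^2\le\frac2J\sum_{j=1}^Jf(A_j)^2+2J\sum_{j=1}^J\big(f(A_j)-f(A_{j-1})\big)^2 .
\]
For $j\ge1$, the set $A_j$ has a unique leader and $g(A_j)=g(A)+j$. So $A_j$ determines $A_{j-1}$, and it arises from at most $R_0+1$ pairs $(A,j)$. Multiply by $W(A)\le W(A_{j-1})$ and sum.

For the second, let $x$ be one of the points counted by $n(A)$. Put $y=x+(R_0+1)e$ and $B=A^{xy}$. Then $y$ is the unique leader of $B$, so $B$ determines $(A,x)$. Write $f(A)^2\le2f(B)^2+2(f(B)-f(A))^2$, and express the exchange of $x$ and $y$ through $2R_0+1$ nearest-neighbor exchanges. The weights along the way are comparable, and each term of $\cE$ is used boundedly many times.

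\step{3: The derivative}
Group the terms of $\langle Wf,\mathcal Sf\rangle$ and $\langle Wf,\mathcal A_0f\rangle$ in pairs $\{A,B\}$ with $B=A^{xy}$ and $h(B)\ge h(A)$. If $h(B)>h(A)$, then $y$ is the unique leader of $B$. Each $B$ thus belongs to boundedly many such pairs, and for these $0<W(B)-W(A)\le C\theta W(B)$. The Schwarz inequality gives
\[
\langle Wf,\mathcal Sf\rangle\le-c\,\cE+C\theta\sqrt{\cN\cE}.
\]

Next, by antisymmetry,
\[
\langle Wf,\mathcal A_0f\rangle=-(1-2\rho)\sum_{h(B)>h(A)}p_a(y-x)f(A)f(B)\big(W(B)-W(A)\big).
\]
Replacing $f(A)$ by $f(B)$ costs at most $C\theta\sqrt{\cN\cE}$. The crowded sets $B$ then contribute $O(\theta\cC)$. If $B$ is not crowded, its leader can be moved back by any $z$ with $|z|\le R_0$ and $e\cdot z>0$, and it remains the leader. Since
\[
\sum_{e\cdot z>0}p_a(z)(1-e^{-\theta e\cdot z})=\tfrac12\theta\,e\cdot m+O(\theta^2),
\]
we obtain
\[
\langle Wf,\mathcal A_0f\rangle\le-\tfrac12\theta(e\cdot\ch)\cN+C\theta\big(\theta\cN+\cC+\sqrt{\cN\cE}\big).
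\]

Finally, $\langle Wf,(\mathcal A_+-\mathcal A_+^*)f\rangle$ is a sum of bounded multiples of $f(A)f(B)(W(B)-W(A))$, where $B=A\cup\{y\}$ and $y$ is within $R_0$ of $A$. In a nonzero term, $B$ is crowded and $y$ is its unique leader. Each $B$ occurs at most once, and each $A$ at most $Cn(A)$ times. By \eqref{hardy}, the sum is at most $C\theta\sqrt{\cC(\cN+\cE)}$.

\step{4: Conclusion}
Add the three bounds. Using $\cC\le\cN$ and \eqref{hardy}, we get
\[
\langle Wf,\LL f\rangle\le-c\,\cE-\tfrac12\theta(e\cdot\ch)\cN+C\theta\big(\theta\cN+J^{-1/2}\cN+\sqrt{J\cN\cE}\big).
\]
The last term is at most $c\,\cE+C\theta^2J\cN$. With $J=\lceil\theta^{-2/3}\rceil$, this gives $\frac d{dt}\cN\le(-\theta\,e\cdot\ch+C\theta^{4/3})\cN$. Since $\cN=1$ at time $0$,
\[
P(Z_t=z)^2\le\exp\{\theta\,e\cdot(z-\ch t)+C\theta^{4/3}t\}.
\]
Take $\theta=T^{-3/4}$ and the best $e$. \qed

\section{Proof of Proposition \ref{p:density}: regions of atypical density}\label{s:density}

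\subsection{A bound for local statistics}
We use two known results. The first is the Feynman--Kac bound \cite[Appendix 1, Section 7]{KL}. For a Markov process with generator $\LL$, started from an invariant measure $\nu$, and for bounded $G_s$,
\begin{equation}\label{FK}
\log E\exp\int_0^tG_s(\eta_s)\,ds\le\int_0^t\sup_f\big\{\nu[fG_s]+\nu[\sqrt f\,\LL\sqrt f]\big\}\,ds .
\end{equation}
The supremum is over densities. Reversibility is not needed.

The second is Yau's inequality \cite{Yau}. Let $\nu_{\Lambda,j}$ be the uniform law on configurations with $j$ particles in a cube $\Lambda$ of side $l$. For every density $f$, with $C$ independent of $l$ and $j$,
\[
\nu_{\Lambda,j}[f\log f]\le Cl^2\sum_{x,y\in\Lambda,\ |x-y|=1}\nu_{\Lambda,j}\big[(\sqrt f(\eta^{x,y})-\sqrt f(\eta))^2\big].
\]

\begin{lem}\label{l:local}
Let $1\le r\le2N$. For $y\in\T$ and $t\le N$, let $Y_{y,t}\ge0$ be a bounded function of the configuration in a cube $\Lambda_y\ni y$ of side at most $Cr$. Let $0\le\pi_t(y)\le1$ be weights with
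\[
\sum_y\pi_t(y)\max_j\log\nu_{\Lambda_y,j}[e^{Y_{y,t}}]\le1 .
\]
Then, for $s\ge C$,
\[
\PP\Big(\int_0^N\sum_y\pi_t(y)Y_{y,t}(\eta_t)\,dt>s\,r^{d+2}N\Big)\le e^{-csN}.
\]
\end{lem}

\begin{proof}
Condition on the configuration outside $\Lambda_y$ and on the number of particles inside. Apply the entropy inequality and Yau's inequality, and sum over $y$. Each bond lies in at most $Cr^d$ of the cubes. By \eqref{H}, for every density $f$,
\[
\nu_\rho\Big[f\sum_y\pi_t(y)Y_{y,t}\Big]\le1-Cr^{d+2}\nu_\rho[\sqrt f\,\LL\sqrt f].
\]
Now use \eqref{FK} with $G_t=cr^{-d-2}\sum_y\pi_t(y)Y_{y,t}$, and Markov's inequality.
\end{proof}

The hypothesis will be checked as follows. With $\rho'=j/|\Lambda|$, we have $\nu_{\Lambda,j}\le(|\Lambda|+1)\nu_{\rho'}$. Under $\nu_{\rho'}$ we use the bounded differences inequality, which gives for instance
\begin{equation}\label{conc}
\nu_{\rho'}\big(|u_r(x)+\rho-\rho'|>s\big)\le2e^{-cs^2r^d}.
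\end{equation}
Also, an event that is negligible under $\nu_\rho$ never occurs during $[0,N]$, outside a negligible event. This follows from a union bound over the first $N^{3d}$ rings, as having more rings is negligible.

\subsection{Proof of (a) for $d\ge3$}
Let $r_*=N^{\kappa/(2d+4)}$, $\gamma=\kappa/(20d)$ and $\delta=N^{-2\gamma}$. For $r=2^jr_*\le N$, let $n_r$ be the number of sites $y$ with $|u_r(y)-u_{2r}(y)|>\delta$. Apply Lemma \ref{l:local} with $\pi=1$, $s=\log^2N$, and $Y_y$ equal to $c\delta^2r^d$ times the indicator of this event. Outside a negligible event,
\[
\int_0^Nn_r\,dt\le C\delta^{-2}r^2N\log^2N\qquad\text{for all these }r.
\]
So, except on a set of times of measure $N^{1-\gamma}$, we have $n_r\le r^2N^{6\gamma}$ for all $r$.

Consider such a time. If $|u_r-u_{2r}|>2\delta$ at some site, then $n_r\ge c(\delta r)^d$ by the Lipschitz bound. Since $d\ge3$, this forces $r\le CN^{(2d+6)\gamma}$. Hence at most $CN^{(4d+18)\gamma}\le N^\kappa/4$ sites have $|u_r-u_{2r}|>2\delta$ for some $r$.

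By \eqref{conc}, outside a negligible event, $|u_{2r}|\le\delta$ at all sites and times for the largest $r$. At all the other sites we therefore have $|u_{r_*}|\le C\delta\log N\le N^{-\gamma}$. \qed

\subsection{An interaction estimate for $d=2$}
The next lemma improves a bound on the area of the atypical region, and at the same time refines the resolution. Put $q=3\cdot10^5$. Integrals without limits are over $\Tc$.

\begin{lem}\label{l:inter}
Let $d=2$ and $V_*\le V\le N^{1.1}$, where $V_*$ is a large constant. Let $\delta\in[0,1]$, and put
\[
r=V^{1/4},\qquad r'=r^{0.98},\qquad \varepsilon(V)=V^{-1/(1000q)}.
\]
Let $\pi_t(x)\in(0,1]$ be a deterministic Lipschitz weight such that, for some function $g\ge0$,
\[
\int\pi_t\le V^{300},\qquad|\nabla\pi_t|\le V^{-2}\pi_t,\qquad|\partial_t\pi_t|\le V^{-2}g(t)\pi_t,\qquad\int_0^Ng\le3R_0N .
\]
With probability at least $1-C\exp(-cNV^{0.001})$, for all $t\le N$ except a set of measure $CNV^{-0.01}$,
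\[
\int\pi_t^q\,\one\{|u_r|>\delta\}\le V\quad\Longrightarrow\quad
\int\pi_t^{3q}\,\one\{|u_{r'}|>\delta+2\varepsilon(V)\}\le V^{0.975}.
\]
\end{lem}

\begin{proof}
\step{1: The equation for $u=u_r$}
We have $\LL u=-\operatorname{div}\mathcal J$, where
\[
\mathcal J(x)=\sum_{y,z}zp(z)\eta(y)(1-\eta(y+z))\int_0^1\iota_r(x-y-sz)\,ds .
\]
Write $\mathcal J=m(\rho+u)(1-\rho-u)+G$ and $\partial=m\cdot\nabla$. Then
\begin{equation}\label{pde}
\LL u=-\ch\cdot\nabla u+\partial(u^2)-\operatorname{div}G .
\end{equation}

The function $\Theta=|G|+r|\nabla u|$ is $C/r$-Lipschitz. Under any $\nu_{\rho'}$, the means of $\mathcal J$ and $\nabla u$ are $m\rho'(1-\rho')$ and $0$. Changing one site changes $\mathcal J$, $u$ and $r\nabla u$ by $O(r^{-2})$. So the supremum $\Theta_y$ of $\Theta$ over the unit square at $y$ satisfies $\nu_{\rho'}(\Theta_y>s)\le Ce^{-cr^2s^2}$.

Let $\tau=r^{-1}\log r$. Apply Lemma \ref{l:local} with $Y_y=cr^2\Theta_y^2\one\{\Theta_y>\tau\}$ and $s=V^{0.001}$. With the required probability,
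\begin{equation}\label{Dbound}
\int_0^N\cD\,dt\le CNV^{0.001},\qquad\text{where}\quad \cD=r^{-2}\int\pi\Theta^2\one\{\Theta>\tau\}.
\end{equation}

\step{2: The functional}
Let $\bar u=(u-\delta)_+$, $v=\pi\bar u\in[0,1]$ and $L=V^{0.7}$. Take a smooth function $0\le\chi\le1$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. Define
\[
\mu=\int v^q,\qquad
\Phi=\int\!\!\int_0^L\Big(1-\frac sL\Big)v^q(x)\,v^{q+1}(x+sm)\,ds\,dx,\qquad
\Psi=\chi(\mu/V)\,\Phi .
\]
Since $\Phi\le L\mu$, we have $0\le\Psi\le2LV$. A jump changes $\mu$ by $O(1/r)$, so in estimating $(\partial_t+\LL)\Psi$ we may assume that $\mu\le3V$. H\"older's inequality then gives, with $\bar\Theta=\Theta+\tau$,
\begin{equation}\label{holder}
\int\pi v^{q-2}\le CV^{1.002},\qquad
H:=\int\pi v^{q-2}\bar\Theta^2\le C\big(\tau^2V^{1.002}+r^2\cD\big).
\end{equation}
Note also that $|\nabla v|\le\pi\bar\Theta/r$.

\step{3: Its drift}
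Expand the change of $\Psi$ at each jump to first order in the change of $u$. By \eqref{pde}, $(\partial_t+\LL)\Psi$ is then the sum of three terms.

\smallskip
(i) The first is the time derivative of $\Psi$ when $u$ moves with velocity $-\ch\cdot\nabla u+\partial(u^2)$. Put $\lambda_n=2n/(n+1)$. For $n=q$ and $n=q+1$, the corresponding derivative of $v^n$ is
\[
(2\delta m-\ch)\cdot\nabla v^n+\lambda_n\partial(\bar uv^n)+O\big(V^{-2}(1+g)v^n\big).
\]
The first two parts leave $\mu$ unchanged, and the first leaves $\Phi$ unchanged. The last part contributes at most $C(1+g)$. For the second part, integrate by parts in $x$ and use
\[
\int_0^L(1-s/L)f'(s)\,ds=-f(0)+\frac1L\int_0^Lf(s)\,ds .
\]
With $W=v^q$, its contribution to the derivative of $\Phi$ is at most
\[
-(\lambda_{q+1}-\lambda_q)\int\bar uv^{2q+1}+\frac CL\int\!\!\int_0^LW(x)W(x+sm)\,ds\,dx .
\]
As $\bar u\ge v$, the first term here is at most $-c\int v^{2q+2}$.

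For the second, let $\widetilde W$ be the average of $W$ over discs of radius $L'=V^{0.4}$. Then $\|W-\widetilde W\|_2\le CL'\|\nabla W\|_2$. Because $m\ne0$, we also have
\[
\frac1L\int_0^L\widetilde W(x+sm)\,ds\le\frac{C\mu}{LL'} .
\]
Moreover, $\|W\|_2^2\le\mu$ and $\|\nabla W\|_2^2\le CH/r^2$. By \eqref{holder}, the second term is at most
\[
C\Big(\frac{V^2}{LL'}+\sqrt V\,L'\|\nabla W\|_2\Big)\le CV^{0.91}(1+\cD).
\]

(ii) The second is $\int\nabla\Psi'\cdot G$, where the variational derivative of $\Psi$ in $u$ is
\begin{align*}
\Psi'(x)=\pi v^{q-1}(x)\Big[&q\chi\int_0^L\big(1-\tfrac sL\big)v^{q+1}(x+sm)\,ds\\
&+(q+1)\chi\,v(x)\int_0^L\big(1-\tfrac sL\big)v^q(x-sm)\,ds+\frac{q\chi'\Phi}V\Big].
\end{align*}
Differentiating in $x$ gives
\[
|\nabla\Psi'(x)|\le\frac{CL}r(\pi v^{q-2}\bar\Theta)(x)+\frac Cr(\pi v^{q-1})(x)\int_{-L}^L(\pi v^{q-1}\bar\Theta)(x+sm)\,ds .
\]
By the Schwarz inequality and \eqref{holder}, this term is at most $CLH/r\le CV^{0.955}(1+\cD)$.

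\smallskip
(iii) The third is the sum of the Taylor remainders. A jump changes $u$ by a function $h$ with $|h|\le Cr^{-3}$, supported in a disc of radius $Cr$. Summing over the possible jumps, we have $\sum h^2\le Cr^{-4}$ and $\sum|h|\le Cr^{-1}$ at each point.

Let $\tilde v=\min(1,v+Cr^{-3})$. Along the segment from $u$ to $u+h$, the first derivative of $\Psi$ is bounded by $CL\int\pi\tilde v^{q-1}|h|$. The second derivative is bounded by $CL\int\pi\tilde v^{q-2}h^2$. For the terms in which $\chi$ is differentiated, this uses $(\int\pi v^{q-1}|h|)^2\le\mu\int\pi v^{q-2}h^2$. The first bound in \eqref{holder} holds for $\tilde v$ as well, so the remainders sum to at most $CLr^{-4}V^{1.002}\le CV^{0.71}$.

The same bounds show that the jumps of $\Psi$ are at most $CL/r$. Their squares sum to at most $CL^2r^{-2}V^{1.002}=CV^{1.902}$.

\step{4: Conclusion}
Altogether,
\[
(\partial_t+\LL)\Psi\le-c\,\one\{\mu\le V\}\int v^{2q+2}+CV^{0.955}(1+\cD+g).
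\]
By (iii) and Bernstein's inequality for martingales, the Dynkin martingale of $\Psi$ at time $N$ is at most $NV^{0.955}$ in absolute value, with the required probability. Also, $2LV\le NV^{0.955}$. Integrating in time and using \eqref{Dbound},
\[
\int_0^N\one\{\mu\le V\}\int v^{2q+2}\,dx\,dt\le NV^{0.96}.
\]
The hypothesis of the implication gives $\mu\le V$. So, except on a set of times of measure $NV^{-0.01}$, it implies
\[
\int\pi^{3q}\one\{u_r>\delta+\varepsilon\}\le\varepsilon^{-2q-2}V^{0.97}\le V^{0.973}.
\]
The same argument applies to $-u_r$, with $m$ replaced by $-m$ in $\partial$ and $\Phi$.

Finally, apply Lemma \ref{l:local} with $Y_y$ equal to $c\varepsilon^2r'^2$ times the indicator that $|u_r-u_{r'}|>\varepsilon$ somewhere in the unit square at $y$. With the required probability,
\[
\int_0^N\!\!\int\pi\,\one\{|u_r-u_{r'}|>\varepsilon\}\,dx\,dt\le CNV^{0.001}r^4(\varepsilon r')^{-2}\le NV^{0.52}.
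\]
One more use of Markov's inequality in $t$ completes the proof.
\end{proof}

\subsection{Proof of (a) and (b) for $d=2$}
Let $V_0=N^{1.1}$ and $\delta_0=N^{-1/100}$. Define $V_{j+1}=V_j^{0.98}$, $\delta_{j+1}=\delta_j+2\varepsilon(V_j)$ and $r_j=V_j^{1/4}$.

If $\{|u_{r_0}|>\delta_0\}$ has area more than $V_0$, then there are $cV_0/r_0^2$ sites, mutually $4r_0$ apart, at which $|u_{r_0}|>\delta_0/2$. By \eqref{conc} and independence, this has $\nu_\rho$-probability at most $\exp(-cN^{1.08})$. So, outside a negligible event, the area is at most $V_0$ at all times.

Let $J$ be the first index with $V_J\le N^{\kappa/2}$; it does not depend on $N$. Apply Lemma \ref{l:inter} with $\pi=1$ for $j=0,\dots,J-1$. Outside a negligible event, and except for times of measure $CNV_J^{-0.01}$, the area of $\{|u_{r_J}|>\delta_J\}$ is at most $V_J$. Both $\delta_J$ and $1/r_J$ are bounded by negative powers of $N$. This gives (a), with $r_*=r_J$ and $\gamma$ small.

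For (b), we continue the iteration for as long as $V_j\ge V_*$, now with weights that follow the tagged particle. Except with probability $e^{-N}$, the particle makes at most $3N$ jumps. Assume this.

For $j\ge J$, let $x_j(t)$ interpolate $X_t$ linearly between the multiples of $V_j$ and the time $N$. Then $|x_j(t)-X_t|\le V_j^2$ except for times of measure $CN/V_j$. The path $x_j$ has length at most $3R_0N$, and it is one of at most $\exp\{CNV_j^{-1}\log V_j\}$ possible paths. If $V_*$ is large, a union bound shows that the conclusion of Lemma \ref{l:inter} holds for all the weights
\[
\pi^j_t(x)=\exp\{-|x-x_j(t)|/V_j^2\}
\]
simultaneously, except with probability $Ce^{-N}$.

When $x_j$ and $x_{j+1}$ are both within $V_j^2$ of $X_t$, we have $\pi^{j+1}\le e^6(\pi^j)^3$. Also, $e^{6q}V_j^{0.975}\le V_{j+1}$. By induction on $j\ge J$,
\[
\int(\pi^j_t)^q\,\one\{|u_{r_j}|>\delta_j\}\le V_j
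\]
up to the first $j$ with $V_j<V_*$, except for times of total measure $CNV_*^{-0.01}$.

For this last $j$, let $k=\lfloor V_*\rfloor$. The weight $\pi^j$ is bounded below on $X_t+[-k,k]^2$. So $|u_{r_j}|\le\delta_j$ on all of this square except an area $Ck$. As $r_j\le V_*^{1/4}$, the density in the square is within $\delta_j+Ck^{-3/4}$ of $\rho$. Finally, $\delta_j\le\delta_0+C\varepsilon(V_*)$. Taking $V_*$ large proves (b). \qed

\section{Proof of Proposition \ref{p:regular}: regular samples}\label{s:regular}

\step{1: Properties {\rm (R1)} and {\rm (R2)}}
The number of rings is Poisson with mean at most $N^{2d+1}$, so exceeding $N^{3d}$ is negligible. Under $\nu_\rho$, the condition in (R2) fails with probability at most $\exp(-cN^{4/3})$. A union bound over the rings gives (R2).

We use the following remark twice. Let $Y_{y,k}\ge0$ be a function of $\eta_{t_k}$ and of the clocks of step $k$ within distance $4R_1$ of $y$. Suppose that $\EE[e^{Y_{y,k}}\,|\,\eta_{t_k}]\le1+N^{-3d}$. Then
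\begin{equation}\label{blocks}
\sum_{y,k}Y_{y,k}\le NT^{d+1}\quad\text{outside a negligible event.}
\end{equation}
To see this, color $\T$ with $CT^d$ colors, so that sites of one color are more than $9R_1$ apart. By conditional independence, the sum over one color and all $k$ has exponential moment at most $e$. It is therefore at most $N\log^2N$ outside a negligible event.

For (R1), let $Y_{y,k}=0$ if $y$ is not fast in step $k$. Otherwise, let it be one plus the number of rings $(y,\cdot)$ in that step. By \eqref{fast} and the Schwarz inequality, \eqref{blocks} applies.

\step{2: Bad sites are unlikely}
By Proposition \ref{p:second}, \eqref{fast} and (F1), a second class particle on $\T$ deviates by more than $\sigma$ from the characteristic in one step with probability at most $\exp(-cT^{1/20})$. This bounds the probability of (B1).

For (B2), fix $a$ and replace the variables on $\{\varphi_k<a\}$ one at a time. Every intermediate configuration has law $\nu_\rho$ and is independent of the word. The replacement at $x$ changes the final value at $y$ only if the second class particle from $x$ ends at $y$. Since $\varphi$ is $1$-Lipschitz, $|y-x-\ch(t_{k+1}-t_k)|>\sigma$. Summing over $x$ and using translation invariance, we see that the probability in (B2) has mean at most $\exp(-cT^{1/20})$. Markov's inequality and a sum over $a$ give
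\[
\PP(y\text{ is bad in step }k)\le\exp(-2T^{1/30}).
\]

\step{3: Reduction to a time integral}
Let $G_{y,k}$ be the set of values of $\eta_{t_k}$ given which $y$ is bad with probability more than $\exp(-T^{1/30})$. By (F1), this set depends only on the ball of radius $3R_1$ around $y$. By Step 2, $\nu_\rho(G_{y,k})\le\exp(-T^{1/30})$.

Let $G^+_{y,k}$ consist of the configurations that agree with a member of $G_{y,k}$ on this ball, except at no more than $2\log^2N$ sites. Then $\nu_\rho(G^+_{y,k})\le\exp(-T^{1/40})$.

Let $Y_{y,k}$ be the indicator that one of the following occurs:
\begin{itemize}
\item $y$ is bad in step $k$ although $\eta_{t_k}\notin G_{y,k}$;
\item more than $\log^2N$ rings touch the ball during $I_k=[t_k,t_k+T^{-d}]$.
\end{itemize}
Then \eqref{blocks} applies. If $y$ is bad and $Y_{y,k}=0$, then $\eta_t\in G^+_{y,k}$ for all $t\in I_k$.

\step{4: Property {\rm (R3)}}
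For $t\in I_k$, let $Y'_{y,t}$ be the indicator of $G^+_{y,k}\cap\{|u_{r_*}(y)|\le T^{-d}\}$. At other times, let $Y'_{y,t}=0$. Take $\alpha<\min(\gamma,\kappa/2)/(d+4)$, so that $R_1\le r_*$ and $N^{-\gamma}\le T^{-d}$.

If $|\rho'-\rho|\le2T^{-d}$, then $\nu_{\rho'}(G^+_{y,k})\le C\nu_\rho(G^+_{y,k})$, because this event involves at most $CT^d$ sites. For all other $\rho'$, \eqref{conc} gives $\nu_{\rho'}(|u_{r_*}(y)|\le T^{-d})\le2\exp(-cT^{-2d}r_*^d)$. So Lemma \ref{l:local} applies with $r=r_*$ and $\pi=1$. Outside a negligible event,
\[
\int_0^N\sum_yY'_{y,t}(\eta_t)\,dt\le N^{1+\kappa/2}\log^2N .
\]

Consider a step $k$ with more than $N^\kappa$ bad sites. By \eqref{blocks}, at most $2N^{1-\kappa}T^{d+1}$ steps have $\sum_yY_{y,k}>N^\kappa/2$. If $k$ is not one of them, then every $t\in I_k$ either is one of the times excluded in Proposition \ref{p:density}(a), or satisfies $\sum_yY'_{y,t}(\eta_t)\ge N^\kappa/4$. The number of steps with more than $N^\kappa$ bad sites is therefore at most
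\[
2N^{1-\kappa}T^{d+1}+T^d\big(N^{1-\gamma}+4N^{1-\kappa/2}\log^2N\big)\le NT^{-2}.
\]
This is (R3). \qed

\end{document}
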